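# Stability of the FEM for the Helmholtz equation with a fixed number of elements per wavelength in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ihlenburg and Babuška proved that the finite element method for the one-dimensional Helmholtz equation on a uniform mesh is stable, uniformly in the wave number $k$, as soon as $kh$ is small ($h$ is the mesh size). In two and three dimensions, uniform stability for elements of fixed degree $p$ has been known only when $k(kh)^{2p}$ is small. We prove it under the condition $kh\le c_0$ alone, for the impedance problem on any Lipschitz polygon or polyhedron, for any degree, and for the uniform refinements of an arbitrary coarse mesh. We give two applications to linear elements on convex polygons. First, the difference between the finite element gradient and its polynomial preserving recovery is $O(kh)$, with no pollution term. Second, an explicit interior penalty term reduces the pollution error from $O(k^3h^2)$ to $O(k^5h^4)$. Finally, an example shows that the stability theorem is false on general quasi-uniform meshes.

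## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded Lipschitz polygon or polyhedron with boundary $\Gamma$ and outward unit normal $n$. For $k\ge1$, the model problem is

$$-\Delta u-k^2u=f\quad\text{in }\Omega,\qquad \frac{\partial u}{\partial n}+\mathrm iku=g\quad\text{on }\Gamma. \tag{1.1}$$

On star-shaped domains its solution satisfies $\|\nabla u\|_{L^2(\Omega)}+k\|u\|_{L^2(\Omega)}\le C(\|f\|_{L^2(\Omega)}+\|g\|_{L^2(\Gamma)})$ with $C$ independent of $k$ (cf. [20]). In computations one often fixes the number of elements per wavelength, that is, the product $kh$. The error then grows with $k$ because of the pollution effect. A more basic question is whether the discrete solution exists in this regime and obeys the same bound as $u$.

In one dimension the answer is yes on uniform meshes, by the theorems of Ihlenburg and Babuška [16, 17]. In higher dimensions, the theory for elements of fixed degree $p$ requires

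$$k(kh)^{2p}\le C_0, \tag{1.2}$$

see [23, 27, 8, 12], and [20, 21] for quasi-optimality under stronger conditions. Condition (1.2) excludes fixed $kh$ for large $k$. Methods with complex penalty terms are stable without it [10, 23], but they rely on artificial dissipation. For the standard method, solvability without (1.2) is known on certain meshes [2] and, for linear elements and fixed $k$, on almost every mesh [11]. It fails on some coarse meshes [2, 6]. These results give no bound on the solution. For finite differences on a square, a related observability estimate was obtained by discrete multipliers in [28].

Two further questions concern the range beyond (1.2). Du, Wu and Zhang [9] studied the polynomial preserving recovery (PPR) operator $G_h$ of [25, 22] for linear elements. They bounded $\|G_hu_h-\nabla u_h\|_{L^2}$ by a multiple of $kh+k(kh)^3$, expected the bound $kh$ on the basis of their experiments, and left the regime of fixed $kh$ open [9, Remark 5.1 and section 6.1]. Also, dispersion analysis and experiments indicate that the continuous interior penalty method (CIP-FEM) with suitable real parameters gains two powers of $kh$ in the pollution error [19, 26]. This was proved for linear elements in one dimension [4]. Zhou and Wu [26] point out that a proof in several dimensions is missing.

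In this work the mesh is a uniform refinement of an arbitrary fixed triangulation $\mathcal T_0$. Our main result, Theorem 5.2, states that the finite element solution of any fixed degree exists, is unique, and satisfies

$$\|\nabla u_h\|_{L^2(\Omega)}+k\|u_h\|_{L^2(\Omega)}\lesssim\|f\|_{L^2(\Omega)}+\|g\|_{L^2(\Gamma)}\qquad\text{whenever } kh\le c_0. \tag{1.3}$$

No convexity, star-shapedness or angle condition is needed. To our knowledge this is the first such estimate for the standard FEM in more than one dimension. For linear elements on convex polygons, and again for $kh\le c_0$, we deduce

$$\|G_hu_h-\nabla u_h\|_{L^2(\Omega)}\lesssim kh\,C_{f,g},\qquad \|\nabla(u-u_h^{\rm CIP})\|_{L^2(\Omega)}\lesssim\big(kh+k(kh)^4\big)C_u .$$

Here $C_{f,g}$ and $C_u$ are scaled norms of the data and of the solution, defined in section 6.

The proof of (1.3) treats the discrete problem as a perturbation of $-\Delta-k^2$ in the whole space. The relative size of the perturbation is small but independent of $k$, whereas a direct perturbation argument would need it to be $O(1/k)$. However, the perturbation is self-adjoint, and it is locally translation invariant along each simplex of $\mathcal T_0$. It can therefore change the direction of a wave only where the wave crosses a face, edge or vertex of $\mathcal T_0$. The energy so transferred is a small fraction of the flux and can be absorbed.

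Waves travelling along faces or edges are handled by frequency cutoffs modelled on the partitions of Graf [13] and Yafaev [24] in many-body scattering. We also use a smooth Feshbach reduction (cf. [1]), the IMS localization formula [7], and a variant of Jaffard's matrix algebra [18].

Section 2 describes the meshes and the methods. Section 3 reformulates the discrete problem in the whole space, section 4 contains the commutator estimates, and section 5 proves (1.3). The applications are in section 6, and the counterexample is in section 7.

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\mathcal T_0$ and $p$, and $A\eqsim B$ if $A\lesssim B\lesssim A$. The letter $c$ denotes a positive constant with the same dependence.

## 2. Preliminaries

We denote by $(\cdot,\cdot)_Q$ and $\|\cdot\|_Q$ the inner product and norm of the complex space $L^2(Q)$, and by $\langle\cdot,\cdot\rangle$ the inner product of $L^2(\Gamma)$. The norm and seminorm of $H^j(\Omega)$ are $\|\cdot\|_j$ and $|\cdot|_j$, and $\|v\|_{1,k}^2=\|\nabla v\|_\Omega^2+k^2\|v\|_\Omega^2$.

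Let $\mathcal T_0$ be any conforming simplicial triangulation of $\Omega$.

**Definition 2.1.** A triangulation $\mathcal T_h$ is a *uniform refinement* of $\mathcal T_0$ if, for some integer $n_h\ge1$, it is obtained by identifying each $K\in\mathcal T_0$ affinely with $\{0\le x_1\le\dots\le x_d\le n_h\}$ and cutting along the hyperplanes $x_i\in\mathbb Z$ and $x_i-x_j\in\mathbb Z$. Its largest element diameter is $h\eqsim1/n_h$.

*Remark* 2.1. In two dimensions each coarse triangle is divided into $n_h^2$ congruent triangles. The choice $n_h=2^l$ gives $l$ steps of the usual regular refinement, also in three dimensions [3]. The equilateral, regular pattern and refined Delaunay meshes used in [9] are all of this type.

Except in section 7, $\mathcal T_h$ is a uniform refinement of $\mathcal T_0$. Let $V_h\subset H^1(\Omega)$ be the space of piecewise polynomials of degree at most $p$ on $\mathcal T_h$, and let $y_I\in V_h$ be the Lagrange interpolant of $y$. Put

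$$a_h(w,v)=(\nabla w,\nabla v)_\Omega+J(w,v),\qquad b_h(w,v)=a_h(w,v)-k^2(w,v)_\Omega+\mathrm ik\langle w,v\rangle .$$

The discrete problem is to find $u_h\in V_h$ with

$$b_h(u_h,v_h)=(f,v_h)_\Omega+\langle g,v_h\rangle\qquad\forall v_h\in V_h. \tag{2.1}$$

The *FEM* is the case $J=0$. By the *CIP-FEM* we mean the case $d=2$, $p=1$ and

$$J(w,v)=-\sum_{e\in\mathcal E_h^0}\frac{\ell_e}{12}\int_e[\partial_nw]\,[\partial_n\bar v]. \tag{2.2}$$

Here $\mathcal E_h^0$ is the set of edges of $\mathcal T_h$ not contained in an edge of $\mathcal T_0$, and $[\partial_nw]$ is the sum of the two outward normal derivatives. The two triangles sharing $e\in\mathcal E_h^0$ form a parallelogram $\Omega_e$, and $\ell_e=|\Omega_e|/h_e$ is their height over $e$, where $h_e$ is the length of $e$. On equilateral meshes $-\ell_e/12=-\sqrt3\,h_e/24$, the value known from dispersion analysis (cf. [19]).

The three normals $n_e$ of a triangle are not parallel, so

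$$|J(v,v)|\le\sum_{\tau\in\mathcal T_h}\frac{|\tau|}3\sum_{e\subset\partial\tau}|\nabla v\cdot n_e|^2\le(1-c)\|\nabla v\|_\Omega^2\qquad\forall v\in V_h. \tag{2.3}$$

Thus for both methods $a_h$ is Hermitian and $a_h(v,v)\eqsim\|\nabla v\|_\Omega^2$ on $V_h$. For $y\in H^2(\Omega)$ and $v\in V_h$ we have

$$J(y,v)=0,\qquad |a_h(y-y_I,v)|\lesssim h|y|_2\|\nabla v\|_\Omega. \tag{2.4}$$

A *coarse simplex* is a closed face, of any dimension from $0$ to $d$, of an element of $\mathcal T_0$. For a coarse simplex $S$ we use the following notation:

- $L_S$ is the linear span of the edge vectors of $S$.
- $\Lambda_S\subset L_S$ is the lattice generated by these vectors divided by $n_h$.
- $Z_S$ is the union of all coarse simplices that do not contain $S$.

If $S\subset K\in\mathcal T_0$, then the mesh in $K$ is part of a $\Lambda_S$-invariant triangulation of $\mathbb R^d$.

**Lemma 2.2.** *(a) If $t\in L_S$ and the segment $[x,x+t]$ does not meet $Z_S$, then $x$ and $x+t$ belong to the same coarse simplices.*

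*(b) Let $\mathbf e_1,\dots,\mathbf e_r$ be nonzero vectors, $r\ge1$. Call $S$ active if $L_S$ contains one of them, and let $\Sigma$ be the union of the inactive coarse simplices. Then*

$$\operatorname{dist}(x,\Sigma)\lesssim\max_{S\text{ active}}\operatorname{dist}(x,Z_S)\qquad\forall x\in\mathbb R^d .$$

*Proof.* (a) Suppose the segment meets a coarse simplex $S'$. Then $S'\supset S$. The barycentric coordinates of $S'$ belonging to vertices outside $S$ are constant on the segment. Hence the segment can leave $S'$ only at a point where the coordinate of a vertex of $S$ vanishes, and such a point lies in $Z_S$.

(b) All elements of $\mathcal T_0$ are active and all vertices are inactive. We claim that $\Sigma=\bigcap_{S\text{ active}}Z_S$. An inactive simplex contains no active one, which gives one inclusion. Conversely, if $S$ is the smallest coarse simplex containing a point $x\in\overline\Omega$, then $x\notin Z_S$. So $S$ is inactive when $x$ lies in the intersection.

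Given $x$, choose in each $Z_S$ with $S$ active a coarse simplex $S'$ nearest to $x$. If the chosen simplices intersect, their intersection lies in $\Sigma$. Hoffman's bound for convex polyhedra [15] then gives $\operatorname{dist}(x,\bigcap S')\lesssim\max\operatorname{dist}(x,S')$. If they do not intersect, compactness gives $\max\operatorname{dist}(x,S')\gtrsim1+|x|\gtrsim\operatorname{dist}(x,\Sigma)$. Only finitely many families of simplices occur, so the constants are uniform. ∎

## 3. A reformulation in the whole space

In sections 3–5 we dilate space by the factor $k$, replace $f$ and $g$ by $k^{-2}f(\cdot/k)$ and $k^{-1}g(\cdot/k)$, and keep all names. Thus $\operatorname{diam}\Omega\eqsim k$, the mesh size is $\eta:=kh$, and (2.1) becomes

$$a_h(u_h,v_h)-(u_h,v_h)_\Omega+\mathrm i\langle u_h,v_h\rangle=(f,v_h)_\Omega+\langle g,v_h\rangle. \tag{3.1}$$

The constant in Lemma 2.2 is unchanged. We extend $f$ and $u_h$ by zero and write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mathbb R^d)$. A function of the frequency $\xi$ also denotes the corresponding Fourier multiplier. The *spectrum* of a function is the support of its Fourier transform.

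Taking $v_h=u_h$ in (3.1) and then the imaginary part gives

$$\|u_h\|_\Gamma^2\le2\|f\|\|u_h\|+\|g\|_\Gamma^2. \tag{3.2}$$

Let $\lambda\ge1$ be a parameter and assume that $\lambda\eta\le1$. All constants are independent of $\lambda$ until it is fixed in the proof of Theorem 5.2.

Put $\Omega^+=\mathbb R^d\setminus\overline\Omega$ and $\mathcal V=V_h\oplus H^1(\Omega^+)\subset L^2(\mathbb R^d)$. For $w\in\mathcal V$, let $\gamma w=(w^-,w^+)$ be the pair of interior and exterior traces, and let $[w]=w^--w^+$. Gradients are taken separately in $\Omega$ and $\Omega^+$. Define

$$q(w,v)=a_h(w,v)+(\nabla w,\nabla v)_{\Omega^+}+(w,v)+\lambda\langle[w],[v]\rangle,\qquad q_1(w,v)=q(w,v)+\langle\gamma w,\gamma v\rangle,$$

and $\|w\|_q^2=q(w,w)$. The multiplicative trace inequality gives $\|\gamma w\|_\Gamma\lesssim\|w\|+\|\nabla w\|\lesssim\|w\|_q$, uniformly in $k\ge1$.

Let $T,T_1:L^2(\mathbb R^d)\to\mathcal V$ be given by

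$$q(Tz,w)=q_1(T_1z,w)=(z,w)\qquad\forall w\in\mathcal V,$$

and let $R=(1-\Delta)^{-1}$ on $\mathbb R^d$. All three operators are self-adjoint on $L^2(\mathbb R^d)$.

We need a norm that measures both locality and translation invariance. For $\alpha\in\mathbb Z^d$, let $1_\alpha$ be multiplication by the indicator function of $\alpha+[0,1)^d$. Write $w^t=w(\cdot+t)$ and $A^tw=(Aw^{-t})^t$, and put $m=2d+1$. For a bounded operator $A$ on $L^2(\mathbb R^d)$, let $\|A\|_{\mathcal A}$ be the least $C$ such that

$$\|1_\alpha A1_\beta\|\le\frac C{(1+|\alpha-\beta|)^m},\qquad\|1_\alpha(A^t-A)1_\beta\|\le\frac C{(1+|\alpha-\beta|+\operatorname{dist}(\alpha,Z_S))^m} \tag{3.3}$$

for all $\alpha,\beta\in\mathbb Z^d$, all coarse simplices $S$, and all $t\in\Lambda_S$ with $|t|\le1$.

The operators of finite norm form a Banach space $\mathcal A$, and

$$\|A\|_{L^2\to L^2}+\|A^*\|_{\mathcal A}\lesssim\|A\|_{\mathcal A},\qquad\|AB\|_{\mathcal A}\lesssim\|A\|_{\mathcal A}\|B\|_{\mathcal A}.$$

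For the last bound, write $(AB)^t-AB=(A^t-A)B^t+A(B^t-B)$ and sum over an intermediate cube. In each summand, one of the two denominators is at least a constant multiple of the required one, and the reciprocal of the other is summable. The space $\mathcal A$ contains every $L^2$-bounded convolution whose kernel decays rapidly away from the origin.

**Lemma 3.1.** *We have $\|T\|_{\mathcal A}+\|T_1\|_{\mathcal A}\lesssim1$ and $\|T-R\|_{\mathcal A}\lesssim\varepsilon:=\lambda^{-1/4}$.*

*Proof.* Steps 1 and 2 are written for $T$ and apply equally to $T_1$.

*Step 1: decay.* Let $I$ be Lagrange interpolation in $\Omega$ and the identity in $\Omega^+$. Let $\theta$ be Lipschitz, and let $\theta_\tau$ be its value at a point of $\tau\in\mathcal T_h$. For $w\in\mathcal V$, inverse estimates give

$$\|I(\theta w)-\theta_\tau w\|_\tau+\eta\|\nabla(I(\theta w)-\theta_\tau w)\|_\tau\lesssim\eta\|\nabla\theta\|_{L^\infty(\tau)}\|w\|_\tau. \tag{3.4}$$

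The bound on the first term also holds with both $L^2$ norms taken over a face of $\tau$.

Let $\omega=e^\mu$, where $\mu$ is real and bounded and $|\nabla\mu|\le\mu_0\le1$. Put $\|w\|_\omega^2=\|\omega\nabla w\|^2+\|\omega w\|^2+\lambda\|\omega[w]\|_\Gamma^2$. Then (3.4) implies

$$\operatorname{Re}q(w,I(\omega^2w))\ge(c-C\mu_0)\|w\|_\omega^2 .$$

Indeed, the errors in the volume terms are $O(\mu_0)\|w\|_\omega^2$. The error in the jump term is $O(\lambda\eta\mu_0)\|\omega[w]\|_\Gamma\|\omega w^-\|_\Gamma$, which has the same bound because $\lambda\eta\le1$. The term $J$ is estimated element by element as in (2.3), since the weights on neighbouring elements differ by a factor $1+O(\mu_0)$. The additional term in $q_1$ contributes at least $-C\mu_0\|w\|_\omega^2$.

Fix $\mu_0$ small and take $w=Tz$. This gives $\|Tz\|_\omega\lesssim\|\omega z\|$. By monotone convergence,

$$\|Tz\|_\omega\lesssim\|z\|\qquad\text{for } z=1_\beta z,\quad\omega(x)=e^{\mu_0|x-\beta|}. \tag{3.5}$$

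In particular $\|1_\alpha T1_\beta\|\lesssim e^{-\mu_0|\alpha-\beta|}$.

*Step 2: translations.* Let $z=1_\beta z$, let $t\in\Lambda_S$ with $|t|\le1$, and put $r=\operatorname{dist}(\beta,Z_S)$. We show that

$$\|(T^t-T)z\|\lesssim e^{-\mu_0r/4}\|z\|. \tag{3.6}$$

We may assume $r\ge100$. By Lemma 2.2(a), in a neighbourhood of the ball $B(\beta,3r/4)$ the translations by $\pm t$ preserve $\Omega$, $\Omega^+$, $\Gamma$ and the coarse simplices. They also map elements to elements there, since every $K\in\mathcal T_0$ meeting this neighbourhood contains $S$. Hence they map functions of $\mathcal V$ supported in that ball into $\mathcal V$, and they preserve $q$ on such functions.

For $i=1,2$, let $\theta_i$ be a cutoff equal to $1$ on $B(\beta,ir/4)$ and to $0$ outside $B(\beta,ir/4+1)$, with $|\nabla\theta_i|\le1$. Put $y=I(\theta_1Tz)$. By (3.4) and (3.5), $\|Tz-y\|_q\lesssim e^{-\mu_0r/4}\|z\|$. For $w\in\mathcal V$ put $w_0=I(\theta_2w)$, so that $\|w_0\|_q\lesssim\|w\|_q$. Then

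$$q(y^{-t},w)=q(y^{-t},w_0)=q(y,w_0^t)=(z^{-t},w)-q(Tz-y,w_0^t).$$

It follows that $\|y^{-t}-Tz^{-t}\|_q\lesssim e^{-\mu_0r/4}\|z\|$, which proves (3.6). The geometric mean of (3.6) and the bound of Step 1 gives the second estimate in (3.3), with exponential decay.

*Step 3: smallness.* Let $y=Rz$, so that $\|y\|_{H^2(\mathbb R^d)}\lesssim\|z\|$. Integration by parts gives $q(y-Tz,w)=\langle\partial_ny,[w]\rangle$ for $w\in\mathcal V$. By (2.4) and the interpolation and trace estimates,

$$|q(Iy-Tz,w)|\lesssim\big(\eta+\lambda^{1/2}\eta^{3/2}+\lambda^{-1/2}\big)\|z\|\|w\|_q\lesssim\lambda^{-1/2}\|z\|\|w\|_q .$$

Hence $\|T-R\|_{L^2\to L^2}\lesssim\lambda^{-1/2}$. The operator $R$ is a convolution with an exponentially decaying kernel, so $T-R$ satisfies the exponential bounds of Steps 1 and 2. Another geometric mean completes the proof. ∎

We now eliminate the frequencies away from the unit sphere. Let

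$$\mathbb A=\big\{\xi\in\mathbb R^d:\ \big||\xi|^2-1\big|\le\delta^{2d+2}/2\big\},$$

where $\delta\in(0,1/20]$ depends only on $\mathcal T_0$ and is specified in section 4. Fix a real radial function $\rho\in C_c^\infty$, supported in $\mathbb A$ and equal to $1$ near the unit sphere. Put $\tilde\rho=(1+|\xi|^2)^{1/2}\rho$.

**Lemma 3.2.** *Let $\lambda$ be sufficiently large. There are self-adjoint operators $A_1,A_2$ with $\|A_1\|_{\mathcal A}\lesssim\varepsilon$, $\|A_2\|_{\mathcal A}\lesssim1$ and $A_2\ge0$ that have the following property. For a solution $u_h$ of (3.1), put*

$$v=(1-\Delta)^{-1/2}\rho u_h,\qquad E=\|f\|+\|g\|_\Gamma+\lambda\|u_h\|_\Gamma,$$

*and let $W=\tilde\rho A_1\tilde\rho$, $B=\tilde\rho A_2\tilde\rho$ and $|z|_B=(Bz,z)^{1/2}$. Then*

$$\|v\|\lesssim\|u_h\|\lesssim\|\tilde\rho v\|_\Omega+E,\qquad|v|_B\lesssim E, \tag{3.7}$$

$$|((-\Delta-1+W)v,z)|\lesssim\|f\|\|z\|+E|z|_B\qquad\forall z\in L^2(\mathbb R^d). \tag{3.8}$$

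*Proof.* Put $F=u_h-2Tu_h\in\mathcal V$ and $\tilde g=(g+(\lambda-\mathrm i)u_h^-,\,-\lambda u_h^-)$. Equation (3.1) says that $q(F,w)=(f,w)+\langle\tilde g,\gamma w\rangle$ for all $w\in\mathcal V$. Taking $w=F$ and $w=Tz$ gives

$$\|F\|_q\lesssim E,\qquad\|\gamma Tu_h\|_\Gamma\lesssim E,\qquad|(F,z)|\lesssim\|f\|\|z\|+E\|\gamma Tz\|_\Gamma. \tag{3.9}$$

Let $P=1-2R$, whose symbol is $(|\xi|^2-1)/(|\xi|^2+1)$, and let $Q=2(R-T)$. Then

$$(P+Q)u_h=F. \tag{3.10}$$

The multiplier $G=(1-\rho^2)/P$ is a smooth real symbol of order zero, so $G\in\mathcal A$. For large $\lambda$, Lemma 3.1 and a Neumann series give $M=(1+GQ)^{-1}\in\mathcal A$ with $\|M-1\|_{\mathcal A}\lesssim\varepsilon$. Applying $G$ to (3.10) and using $\rho^2u_h=\tilde\rho v$, we find

$$u_h=M\tilde\rho v+MGF. \tag{3.11}$$

Since $M^*=(1+QG)^{-1}$, we have $QM=M^*Q$ and $1-QMG=M^*$. In particular $A_1:=QM$ is self-adjoint. Applying $\tilde\rho$ to (3.10) and inserting (3.11) gives

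$$(-\Delta-1+W)v=\tilde\rho M^*F. \tag{3.12}$$

Next, $(T_1z,z)=\max_{w\in\mathcal V}\{2\operatorname{Re}q(Tz,w)-q_1(w,w)\}$. Therefore

$$((T-T_1)z,z)=\min_{w\in\mathcal V}\big(\|w-Tz\|_q^2+\|\gamma w\|_\Gamma^2\big)\eqsim\|\gamma Tz\|_\Gamma^2 .$$

The upper bound follows by taking $w=Tz$, and the lower bound from the trace inequality. Put $A_2=M^*(T-T_1)M$. Then $|z|_B\eqsim\|\gamma TM\tilde\rho z\|_\Gamma$.

Now (3.8) follows from (3.12) and (3.9), and $|v|_B\lesssim E$ follows from (3.11) and (3.9). Finally, $u_h$ vanishes outside $\Omega$, so (3.11) gives $\|u_h\|\le\|\tilde\rho v\|_\Omega+C\varepsilon\|u_h\|+CE$. This proves (3.7). ∎

## 4. Frequency cutoffs and commutator estimates

Let $\mathcal H$ be the finite set of hyperplanes $L_S$ with $\dim S=d-1$. Let $\mathcal X$ consist of $\mathbb R^d$ and all intersections of members of $\mathcal H$. It contains every $L_S$, including $\{0\}$. Below, $X,Y,Z$ range over $\mathcal X$ and $H$ ranges over $\mathcal H$. The orthogonal projection onto $X$ is $\Pi_X$. Two spaces are *incomparable* if neither contains the other.

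Choose $C_*\ge1$ such that

$$\operatorname{dist}(\xi,X\cap Y)\le C_*\big(\operatorname{dist}(\xi,X)+\operatorname{dist}(\xi,Y)\big)\qquad\forall\xi,X,Y.$$

Put $\delta=1/(20C_*)$ and $\delta_X=\delta^{1+\dim X}$. Fix a smooth function $\vartheta:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Define

$$\psi_X(\xi)=\vartheta\Big(\frac{1-|\Pi_X\xi|^2}{\delta_X^2}\Big),\qquad\Psi_Y=\prod_{X\subset Y}\psi_X .$$

Then $\psi_{\{0\}}=1$, and $\psi_{\mathbb R^d}=0$ on $\mathbb A$. Since $1-|\Pi_X\xi|^2=\operatorname{dist}(\xi,X)^2+1-|\xi|^2$, for $\xi\in\mathbb A$ we have

$$\psi_X(\xi)\ne0\ \Rightarrow\ \operatorname{dist}(\xi,X)>\delta_X/2,\qquad\psi_X(\xi)\ne1\ \Rightarrow\ \operatorname{dist}(\xi,X)<2\delta_X. \tag{4.1}$$

If $X$ and $Y$ are incomparable, then $\delta_X,\delta_Y\le\delta\,\delta_{X\cap Y}$, and (4.1) implies

$$(1-\psi_X)(1-\psi_Y)\psi_{X\cap Y}=0\quad\text{on }\mathbb A. \tag{4.2}$$

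An *index* $j$ consists of a space $X=X_j\ne\{0\}$ together with a choice of unit normal $\nu_H$ for each $H\not\supset X$. There is at least one such $H$, and there are finitely many indices. Define

$$\zeta_j=(1-\psi_X)\prod_{H\not\supset X}\vartheta\Big(\frac{\nu_H\cdot\Pi_X\xi}{\delta_X}\Big),\qquad\chi_j=\zeta_j\prod_{Y\subsetneq X}\psi_Y,\qquad\tilde\chi_j=\prod_{Y\text{ incomparable with }X}\psi_Y. \tag{4.3}$$

The functions $\zeta_j$ and $\chi_j$ depend only on $\Pi_X\xi$.

**Lemma 4.1.** *The following hold on $\mathbb A$.*

*(a) $\tilde\chi_j\chi_j=\chi_j$.*

*(b) If $\chi_j(\xi)\ne0$, then $\nu_H\cdot\xi\ge\delta^{d+1}$ for all $H\not\supset X_j$.*

*(c) $\Psi_Y=\sum_{j:\,X_j\not\subset Y}\chi_j$ for every $Y$. In particular $\sum_j\chi_j=1$.*

*Proof.* Part (a) follows from (4.2).

Put $\chi_X=(1-\psi_X)\prod_{Y\subsetneq X}\psi_Y$. If $\chi_X(\xi)\ne0$ and $H\not\supset X$, then by (4.1)

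$$\operatorname{dist}(\xi,H)\ge\frac{\delta_{X\cap H}}{2C_*}-2\delta_X\ge8\delta_X .$$

So $\nu_H\cdot\Pi_X\xi$ has the sign of $\nu_H\cdot\xi$ and modulus at least $6\delta_X$. This proves (b). It also shows that $\sum_{j:\,X_j=X}\chi_j=\chi_X$.

For (c), fix $\xi\in\mathbb A$ and a minimal $Z$ with $\psi_Z(\xi)=0$. By (4.2), the spaces $X\subset Z$ with $\psi_X(\xi)\ne1$ form a chain $X^1\subsetneq\dots\subsetneq X^r=Z$, and $\psi_X(\xi)=1$ for every $X$ incomparable with $Z$. Let $\pi_i=\psi_{X^1}(\xi)\cdots\psi_{X^i}(\xi)$, so that $\pi_0=1$ and $\pi_r=0$. Then $\chi_{X^i}(\xi)=\pi_{i-1}-\pi_i$, and all other $\chi_X$ vanish at $\xi$. If $Y$ contains exactly the first $l$ members of the chain, both sides of (c) equal $\pi_l$. ∎

We measure functions by their mass in slabs and tubes of unit width:

$$\|w\|_{(Y)}^2=\sup_{x_0\in\mathbb R^d}\int_{\operatorname{dist}(x,\,x_0+Y)\le1}|w|^2,\qquad N_j(w)=\max_{H\not\supset X_j}\|w\|_{(H)},\qquad N(v)=\max_jN_j(\chi_jv).$$

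By Lemma 4.1(b), $N(v)$ measures each part of $v$ only in slabs that it crosses transversally. The norms $\|\cdot\|_{(Y)}$ are translation invariant, so multipliers in $C_c^\infty$ are bounded in them.

If $X_j\not\subset Y$, then some $H\supset Y$ does not contain $X_j$. Together with Lemma 4.1(c), this gives

$$\|w\|_{(Y)}\le N_j(w)\ \text{ if }X_j\not\subset Y,\qquad\|\Psi_Yv\|_{(Y)}\lesssim N(v)\ \text{ if $v$ has spectrum in }\mathbb A. \tag{4.4}$$

We also have, for any $x_0$,

$$\iint\frac{|w(x)||v(y)|\,dx\,dy}{(1+|x-y|+\operatorname{dist}(x,x_0+Y))^m}\lesssim\|w\|_{(Y)}\|v\|_{(Y)}. \tag{4.5}$$

To see this, note that the weight is symmetric in $x$ and $y$ up to a constant. Apply the Cauchy–Schwarz inequality and integrate out one variable. This leaves the weight $(1+\operatorname{dist}(\cdot,x_0+Y))^{-d-1}$, which is summable over a lattice of tubes parallel to $Y$.

Fix a real radial $\rho_1\in C_c^\infty$ equal to $1$ on $\mathbb A$. For $A\in\mathcal A$, the operator $\rho_1A\rho_1$ has the smooth kernel $\mathcal K(x,y)=(A\check\rho_1(\cdot-y),\check\rho_1(\cdot-x))$, where $\check\rho_1$ is the inverse Fourier transform of $\rho_1$. By (3.3), for $t\in\Lambda_S$ with $|t|\le1$,

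$$|\mathcal K(x,y)|\lesssim\frac{\|A\|_{\mathcal A}}{(1+|x-y|)^m},\qquad|\mathcal K(x+t,y+t)-\mathcal K(x,y)|\lesssim\frac{\|A\|_{\mathcal A}}{(1+|x-y|+\operatorname{dist}(x,Z_S))^m}. \tag{4.6}$$

A *symbol* is a smooth function $s(\xi,\xi')$ supported in $\mathbb A\times\mathbb A$. Let $A[s]$ be the operator with kernel $s(-\mathrm i\nabla_x,\mathrm i\nabla_y)\mathcal K$. This kernel is the convolution of $\mathcal K$ with a Schwartz function, so it also satisfies (4.6).

Multiplying $s$ by $\theta(\xi)$ or by $\theta(\xi')$ composes $A[s]$ with the multiplier $\theta$ on the left or on the right, respectively. In particular $\tilde\rho A\tilde\rho=A[s_0]$ with $s_0=\tilde\rho(\xi)\tilde\rho(\xi')$. Multiplying $s$ by $e^{\mathrm it\cdot(\xi-\xi')}$ shifts both arguments of the kernel by $t$.

In the next two lemmas the constants may depend on $s$ and on the vectors $\mathbf e_i$. We will use only finitely many choices, all determined by $\mathcal T_0$.

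**Lemma 4.2.** *Let $A\in\mathcal A$, let $s$ be a symbol, and let $s'=s\prod_{i=1}^r\mathbf e_i\cdot(\xi-\xi')$ with nonzero vectors $\mathbf e_i$ and $r\ge1$. Then*

$$|(A[s']v,w)|\lesssim\|A\|_{\mathcal A}\max_Y\|v\|_{(Y)}\|w\|_{(Y)},$$

*where the maximum is over the spaces $Y\in\mathcal X$ that contain none of the $\mathbf e_i$.*

*Proof.* Let $S$ be active in the sense of Lemma 2.2(b), say $\mathbf e_i\in L_S$. Since $\eta\le1$, the space $L_S$ has a basis of vectors $t_l\in\Lambda_S$ that are parallel to edges of $S$ and satisfy $1/2\le|t_l|\le1$. The coordinates of $\mathbf e_i$ in this basis are bounded independently of $k$ and $h$.

On $\mathbb A\times\mathbb A$ we have $|t_l\cdot(\xi-\xi')|\le3$, and the function $x/(e^{\mathrm ix}-1)$ is smooth for $|x|<2\pi$. Hence

$$s'=\sum_ls_l\,\big(e^{\mathrm it_l\cdot(\xi-\xi')}-1\big)$$

with symbols $s_l$ whose derivatives are uniformly bounded. So the kernel of $A[s']$ is bounded by the last expression in (4.6).

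This holds for every active $S$. By Lemma 2.2(b), we may therefore replace $Z_S$ by $\Sigma$ in that expression. The set $\Sigma$ is a finite union of inactive simplices $S$, and we apply (4.5) with $Y=L_S$ to each of them. ∎

For a function $\theta(\xi)$, write $\mathrm d\theta=\theta(\xi)-\theta(\xi')$. The next lemma is the central estimate.

**Lemma 4.3.** *Let $A\in\mathcal A$, let $s$ be a symbol, and let $v,w\in L^2(\mathbb R^d)$. Then*

$$|(A[s\,\mathrm d\chi_j]v,w)|\lesssim\|A\|_{\mathcal A}N_j(v)N_j(w). \tag{4.7}$$

*If $v$ has spectrum in $\mathbb A$, then also*

$$|(A[s\,\tilde\chi_j(\xi)\,\mathrm d\chi_j]v,w)|\lesssim\|A\|_{\mathcal A}N(v)N_j(w). \tag{4.8}$$

*Proof.* Put $X=X_j$. If a smooth function $\theta$ depends only on $\Pi_Y\xi$, Taylor's formula gives

$$\mathrm d\theta=\sum_l\theta_l(\xi,\xi')\ \mathbf e_l\cdot(\xi-\xi'), \tag{4.9}$$

where the $\mathbf e_l$ form a basis of $Y$ and the $\theta_l$ are smooth. Apply this to $\chi_j$ with $Y=X$. A space that misses a vector of $X$ does not contain $X$, so (4.7) follows from Lemma 4.2 and (4.4).

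For (4.8), consider the factors of $\chi_j$ and $\tilde\chi_j$ in (4.3). They are $\zeta_j$, to which we attach the space $X$, and all the $\psi_Y$ with $Y\not\supset X$, to which we attach $Y$. In $\tilde\chi_j(\xi)(\chi_j(\xi)-\chi_j(\xi'))$, substitute $\theta(\xi)=\theta(\xi')+\mathrm d\theta$ for each factor $\theta$ and expand. This gives

$$\tilde\chi_j(\xi)\,\mathrm d\chi_j=\sum_{\mathcal I}\ \prod_{\theta\in\mathcal I}\mathrm d\theta\prod_{\theta\notin\mathcal I}\theta(\xi'),$$

where $\mathcal I$ runs over the sets of factors that contain at least one factor of $\chi_j$.

Fix $\mathcal I$ and expand each $\mathrm d\theta$ by (4.9). Lemma 4.2 applies to each resulting term, with one vector $\mathbf e_\theta$ from the space attached to each $\theta\in\mathcal I$, and with $v$ replaced by

$$v_{\mathcal I}=\Big(\rho_1\prod_{\theta\notin\mathcal I}\theta\Big)v .$$

Let $Y$ contain none of the $\mathbf e_\theta$. One of these vectors lies in $X$, so $X\not\subset Y$ and $\|w\|_{(Y)}\le N_j(w)$.

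Now let $Y'\subset Y$ with $Y'\in\mathcal X$. Then $Y'\not\supset X$, so $\psi_{Y'}$ is one of the factors. It is not in $\mathcal I$, because otherwise its vector would lie in $Y$. Thus $v_{\mathcal I}$ is obtained from $\Psi_Yv$ by a multiplier in $C_c^\infty$, and (4.4) gives $\|v_{\mathcal I}\|_{(Y)}\lesssim N(v)$. ∎

## 5. Stability under the condition $kh\le c_0$

Fix a real Schwartz function $\sigma$ on $\mathbb R$ with spectrum in $[-\delta^{d+1}/2,\delta^{d+1}/2]$, such that $\sigma>0$ on $[-1,1]$ and $\int\sigma^2=1$. Given an index $j$, a hyperplane $H\not\supset X_j$ and a point $x_0$, put

$$\chi=\chi_j,\qquad\tilde\chi=\tilde\chi_j,\qquad\sigma_0(x)=\sigma(\nu_H\cdot(x-x_0)),\qquad\varphi(x)=\int_{-\infty}^{\nu_H\cdot(x-x_0)}\sigma^2 .$$

Considering separately the cases where $|x-y|$ is larger or smaller than $\frac12\operatorname{dist}(x,x_0+H)$, we see that

$$\frac{|\varphi(x)-\varphi(y)|}{(1+|x-y|)^m}\lesssim\frac1{(1+|x-y|+\operatorname{dist}(x,x_0+H))^m}. \tag{5.1}$$

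We will test (3.8) with $\chi\varphi\chi v$, where $\chi$ acts as a Fourier multiplier and $\varphi$ by multiplication. The next lemma controls the boundary term.

**Lemma 5.1.** *For $v$ and $B$ as in Lemma 3.2, $\ |\chi\varphi\chi v|_B\lesssim|v|_B+N(v)$.*

*Proof.* For $\theta\in[0,1]$ put $\theta^\sharp=(1-\theta^2/2)^{1/2}$. Then

$$1-\tfrac12\theta_1\theta_2-\theta_1^\sharp\theta_2^\sharp=\tfrac14(\theta_1-\theta_2)^2+\tfrac12(\theta_1^\sharp-\theta_2^\sharp)^2=(\theta_1-\theta_2)^2\kappa(\theta_1,\theta_2),$$

with $\kappa$ smooth, real and symmetric. For $\theta=\chi$ or $\theta=\varphi$, let $B_\theta=B-\frac12\theta B\theta-\theta^\sharp B\theta^\sharp$. Since $B\ge0$,

$$\tfrac12|\theta z|_B^2\le|z|_B^2+|(B_\theta z,z)|. \tag{5.2}$$

We apply (5.2) three times. Put $w=\chi v$, so that $N_j(\varphi w)\le N_j(w)\le N(v)$.

First, $B_\chi=A_2[s(\mathrm d\chi)^2]$ with a real symmetric symbol $s$. By Lemma 4.1(a), on $\mathbb A\times\mathbb A$,

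$$(\mathrm d\chi)^2=\chi(\xi)\tilde\chi(\xi)\,\mathrm d\chi-\chi(\xi')\tilde\chi(\xi')\,\mathrm d\chi .$$

The second term, including its sign, is the first with $\xi$ and $\xi'$ exchanged. It therefore gives the adjoint operator. By (4.8),

$$|(B_\chi v,v)|\le2|(A_2[s\tilde\chi(\xi)\,\mathrm d\chi]v,w)|\lesssim N(v)^2 .$$

Second, the kernel of $B_\varphi$ is bounded by a multiple of the left-hand side of (5.1). So (4.5) gives $|(B_\varphi w,w)|\lesssim\|w\|_{(H)}^2\le N(v)^2$.

Third, (4.7) gives $|(B_\chi\varphi w,\varphi w)|\lesssim N_j(\varphi w)^2\le N(v)^2$.

The lemma follows from (5.2) with $(\theta,z)=(\chi,v)$, $(\varphi,w)$ and $(\chi,\varphi w)$. ∎

We can now prove the main result, which we state in the original variables.

**Theorem 5.2.** *Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded Lipschitz polygon or polyhedron, let $\mathcal T_0$ be any conforming triangulation of $\Omega$, and let $p\ge1$. There are constants $c_0,C>0$, depending only on $\mathcal T_0$ and $p$, with the following property. If $k\ge1$ and $\mathcal T_h$ is a uniform refinement of $\mathcal T_0$ with*

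$$kh\le c_0,$$

*then for all $f\in L^2(\Omega)$ and $g\in L^2(\Gamma)$ the FEM (2.1) has a unique solution, and*

$$\|u_h\|_{1,k}\le C\big(\|f\|_\Omega+\|g\|_\Gamma\big). \tag{5.3}$$

*Moreover,*

$$\inf_{0\ne w\in V_h}\ \sup_{0\ne z\in V_h}\frac{|b_h(w,z)|}{\|w\|_{1,k}\|z\|_{1,k}}\ge\frac1{Ck}. \tag{5.4}$$

*The same holds for the CIP-FEM.*

*Proof.* We work in the dilated variables. Let $u_h$ be any solution of (3.1), and take $v$, $W$ and $E$ from Lemma 3.2. Put $w=\chi v$ and $N=N(v)$, which is finite because $v\in L^2$. We estimate the imaginary part of $((-\Delta-1+W)v,\chi\varphi w)$.

Integration by parts gives

$$\operatorname{Im}((-\Delta-1)v,\chi\varphi w)=\operatorname{Im}\int\sigma_0^2\,(\nu_H\cdot\nabla w)\,\bar w=\operatorname{Im}(\nu_H\cdot\nabla(\sigma_0w),\sigma_0w)\ge\tfrac12\delta^{d+1}\|\sigma_0w\|^2. \tag{5.5}$$

The inequality holds because, by Lemma 4.1(b), $\nu_H\cdot\xi\ge\delta^{d+1}/2$ on the spectrum of $\sigma_0w$.

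By Lemma 4.1(a),

$$\chi Wv=\tilde\chi(\chi W-W\chi)v+\widetilde Ww,\qquad\widetilde W:=\tilde\chi W\tilde\chi .$$

The first operator on the right is $A_1[s_0\tilde\chi(\xi)\,\mathrm d\chi]$. By (4.8), its contribution to $(\chi Wv,\varphi w)$ is $O(\varepsilon N^2)$. The operator $\widetilde W$ is self-adjoint, so by (4.6), (5.1) and (4.5),

$$2|\operatorname{Im}(\widetilde Ww,\varphi w)|=|((\varphi\widetilde W-\widetilde W\varphi)w,w)|\lesssim\varepsilon\|w\|_{(H)}^2\le\varepsilon N^2 .$$

Combining these bounds with (5.5), (3.8), (3.7) and Lemma 5.1, we obtain

$$\|\sigma_0\chi_jv\|^2\lesssim\varepsilon N^2+\|f\|\|u_h\|+E(E+N).$$

Taking the supremum over $x_0$, $H$ and $j$ yields

$$N^2\le C_1\big(\varepsilon N^2+\|f\|\|u_h\|+E^2+EN\big),$$

with $C_1$ independent of $k$, $h$ and $\lambda$.

Now fix $\lambda$ so large that Lemma 3.2 applies and $C_1\varepsilon\le1/2$, and put $c_0=1/\lambda$. For $\eta=kh\le c_0$ we get

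$$N^2\lesssim\|f\|\|u_h\|+E^2 .$$

For each $j$, the domain $\Omega$ is covered by $O(k)$ unit slabs parallel to a hyperplane $H\not\supset X_j$. Since $v=\sum_j\chi_jv$, it follows that $\|\tilde\rho v\|_\Omega^2\lesssim kN^2$. By (3.7) and (3.2),

$$\|u_h\|^2\lesssim k\big(\|f\|\|u_h\|+E^2\big)\lesssim k\big(\|f\|\|u_h\|+\|f\|^2+\|g\|_\Gamma^2\big).$$

Hence $\|u_h\|\lesssim k\|f\|+k^{1/2}\|g\|_\Gamma$. The real part of (3.1) with $v_h=u_h$, together with (3.2), gives the same bound for $\|\nabla u_h\|_\Omega$. Undoing the dilation gives (5.3). This implies uniqueness, and existence follows because $V_h$ is finite dimensional.

Finally, in the original variables, let $w\in V_h$ and define $z\in V_h$ by $b_h(y,z)=2k^2(y,w)_\Omega$ for all $y\in V_h$. Since $b_h(y,z)=b_h(\bar z,\bar y)$, estimate (5.3) gives $\|z\|_{1,k}\lesssim k\|w\|_{1,k}$. Also $\operatorname{Re}b_h(w,w+z)=a_h(w,w)+k^2\|w\|_\Omega^2\gtrsim\|w\|_{1,k}^2$. This proves (5.4). ∎

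*Remark* 5.1. The size of $\Omega$ in wavelengths enters only after the term $\varepsilon N^2$ has been absorbed. This is why $c_0$ does not depend on $k$. In the duality arguments leading to (1.2), the perturbation is multiplied by the norm of the solution operator before it is absorbed.

## 6. The recovered gradient and the pollution error

In this section $\Omega$ is a convex polygon, $p=1$, $kh\le c_0$, and we use the original variables. Let $\|g\|_{1/2}$ be the sum of the $H^{1/2}$ norms of $g$ over the sides of $\Omega$. We assume that it is finite and put

$$C_{f,g}=\|f\|_\Omega+\|g\|_\Gamma+k^{-1}\|g\|_{1/2}.$$

We use two known facts. First, weak solutions of the Neumann problem on a convex polygon satisfy $\|y\|_2\lesssim\|y-\Delta y\|_\Omega+\|\partial_ny\|_{1/2}$ [14]. Second, the solution of (1.1) satisfies $\|u\|_{1,k}\lesssim\|f\|_\Omega+\|g\|_\Gamma$ [20]. Together they give $\|u\|_2\lesssim kC_{f,g}$.

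**Lemma 6.1.** *For either method there is $y\in H^2(\Omega)$ with*

$$\|y-u_h\|_1+h\|y\|_2\lesssim kh\,C_{f,g}. \tag{6.1}$$

*Moreover, summing over the edges of $\mathcal T_h$,*

$$\sum_{e\not\subset\Gamma}h_e\|[\partial_nu_h]\|_e^2+\sum_{e\subset\Gamma}h_e\|\partial_nu_h+\mathrm iku_h-g\|_e^2\lesssim(kh\,C_{f,g})^2. \tag{6.2}$$

*Proof.* Let $y$ solve $y-\Delta y=f+(k^2+1)u_h$ with $\partial_ny=g-\mathrm iku_h$. By Theorem 5.2,

$$\|y\|_2\lesssim\|f\|_\Omega+k^2\|u_h\|_\Omega+\|g\|_{1/2}+k\|u_h\|_1\lesssim kC_{f,g}.$$

By (2.1) and (2.4), $a_h(y-u_h,v_h)+(y-u_h,v_h)_\Omega=0$ for all $v_h\in V_h$. Taking $v_h=y_I-u_h$ gives (6.1). The quantities in (6.2) are the jumps and boundary values of $\partial_n(u_h-y)$, so (6.2) follows from the trace inequality on each element. ∎

For the PPR operator $G_h:V_h\to V_h\times V_h$ we use only two standard properties [22, 25]. It is locally bounded, that is, $\|G_hv_h\|_\tau\lesssim\|\nabla v_h\|_{\tilde\tau}$, where $\tilde\tau$ is the intersection of $\Omega$ with a ball of radius $O(h)$ around $\tau$. It also reproduces the gradients of linear polynomials.

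**Theorem 6.2.** *If $kh\le c_0$, the linear finite element solution satisfies*

$$\|G_hu_h-\nabla u_h\|_\Omega\lesssim kh\,C_{f,g}, \tag{6.3}$$

$$\|u-u_h\|_{1,k}\lesssim\min\{1,\ kh+k(kh)^2\}\,C_{f,g}. \tag{6.4}$$

*Proof.* The two properties of $G_h$ and the Poincaré inequality give

$$\|G_hu_h-\nabla u_h\|_\tau\lesssim\inf_{\mathbf c\in\mathbb C^2}\|\nabla u_h-\mathbf c\|_{\tilde\tau}\lesssim\|\nabla(u_h-y)\|_{\tilde\tau}+h|y|_{H^2(\tilde\tau)} .$$

Summing the squares and using (6.1) proves (6.3).

The following duality argument applies to both methods. Let $\tilde u\in V_h$ and $w_h=\tilde u-u_h$. We have $\|w_h\|_{1,k}^2\lesssim|b_h(w_h,w_h)|+k^2\|w_h\|_\Omega^2$ and $b_h(w_h,w_h)=b_h(\tilde u-u,w_h)$. With (2.3) and (2.4), this gives

$$\|u-u_h\|_{1,k}\lesssim\|u-\tilde u\|_{1,k}+h|u|_2+k\|w_h\|_\Omega. \tag{6.5}$$

Let $z\in V_h$ solve (2.1) with data $(\bar w_h,0)$. Put $r_e=[\partial_nz]$ on interior edges and $r_e=\partial_nz+\mathrm ikz$ on boundary edges. By (5.3) and (6.2),

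$$\|z\|_{1,k}\lesssim\|w_h\|_\Omega,\qquad\Big(\sum_eh_e\|r_e\|_e^2\Big)^{1/2}\lesssim kh\|w_h\|_\Omega. \tag{6.6}$$

Since $\|w_h\|_\Omega^2=b_h(z,\bar w_h)=b_h(w_h,\bar z)=b_h(\tilde u-u,\bar z)$, integration by parts gives

$$\|w_h\|_\Omega^2=\sum_e\int_e(\tilde u-u)r_e+J(\tilde u,\bar z)-k^2\int_\Omega(\tilde u-u)z. \tag{6.7}$$

For the FEM take $\tilde u=u_I$. Then (6.6) and (6.7) give $\|w_h\|_\Omega\lesssim kh^2|u|_2$, and (6.5) gives the second bound in (6.4). The first follows from (5.3) and the bound on $u$. ∎

*Remark* 6.1. Estimate (6.3) is the bound expected in [9, Remark 5.1], for the present class of meshes and with the norm $C_{f,g}$ of the data in place of the solution-dependent constant used there.

For the CIP-FEM we assume $u\in W^{4,\infty}(\Omega)$, write $|u|_{j,\infty}$ for the seminorm of $W^{j,\infty}(\Omega)$, and put

$$C_u=\max_{2\le j\le4}k^{1-j}|u|_{j,\infty}.$$

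For a plane wave with wave number $k$, $C_u\eqsim\|u\|_{1,k}$.

**Theorem 6.3.** *If $kh\le c_0$, the solution of the CIP-FEM (2.1)–(2.2) satisfies*

$$\|u-u_h\|_{1,k}\lesssim\big(kh+k(kh)^4\big)C_u .$$

*Proof.* In each $K\in\mathcal T_0$ the small triangles have edge vectors $\pm\mathbf t_1,\pm\mathbf t_2,\pm\mathbf t_3$, with $\mathbf t_1+\mathbf t_2+\mathbf t_3=0$. Define $\tilde u\in V_h$ by $\tilde u=u$ at the nodes on coarse edges, and by

$$\tilde u=u-\frac1{24}\sum_{i=1}^3D^2u[\mathbf t_i,\mathbf t_i]$$

at the other nodes. Then

$$|\tilde u-u|+h|\nabla(\tilde u-u)|\lesssim h^2|u|_{2,\infty}\quad\text{a.e. in }\Omega. \tag{6.8}$$

So the first two terms in (6.5) are $O(kh\,C_u)$, and it remains to estimate (6.7). Call $e\in\mathcal E_h^0$ *regular* if the closed parallelogram $\Omega_e$ meets no coarse edge. There are $O(h^{-2})$ regular edges and $O(h^{-1})$ other edges.

*The edge terms.* A regular edge contributes $c_e\int_er_e$ to the first two terms of (6.7), where

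$$c_e=\frac1{h_e}\int_e(\tilde u-u)-\frac{\ell_e}{12}[\partial_n\tilde u].$$

We claim that $c_e=0$ if $u$ is a cubic polynomial on $\Omega_e$. Let $x_1,x_2$ be the endpoints of $e$, let $x_e$ be its midpoint, and let $x_3,x_3'$ be the other vertices of $\Omega_e$. We may take $\mathbf t_1=x_3-x_1$, $\mathbf t_2=x_2-x_3$ and $\mathbf t_3=x_1-x_2$. Put $u_{il}=D^2u(x_e)[\mathbf t_i,\mathbf t_l]$. By symmetry about $x_e$,

$$\frac1{h_e}\int_e(u_I-u)=\frac{u_{33}}{12},\qquad\ell_e[\partial_nu_I]=u(x_1)+u(x_2)-u(x_3)-u(x_3')=u_{12}.$$

The function $u_I-\tilde u$ is linear on $\Omega_e$, with value $(u_{11}+u_{22}+u_{33})/24$ at $x_e$. Since $u_{33}=u_{11}+2u_{12}+u_{22}$,

$$c_e=\frac{u_{33}-u_{12}}{12}-\frac{u_{11}+u_{22}+u_{33}}{24}=0 .$$

For general $u$, Taylor's formula now gives $|c_e|\lesssim h^4|u|_{4,\infty}$. By (6.8), each of the other edges contributes at most $Ch^2|u|_{2,\infty}\int_e|r_e|$. By the Cauchy–Schwarz inequality and (6.6), the edge terms together are bounded by a multiple of

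$$\big(h^3|u|_{4,\infty}+h^{3/2}|u|_{2,\infty}\big)kh\|w_h\|_\Omega\le\big(k^4h^4+k^2h^{5/2}\big)C_u\|w_h\|_\Omega. \tag{6.9}$$

*The volume term.* In each $K$ take the regular edges parallel to one fixed side of $K$. Their parallelograms do not overlap, and they cover $\Omega$ except for a set of area $O(h)$.

On such a parallelogram, the linear map $u\mapsto\tilde u-u$ annihilates linear polynomials and commutes with reflection in $x_e$. For quadratic $u$, the mean of $u_I-u$ over each triangle is $\frac1{24}\sum_iD^2u[\mathbf t_i,\mathbf t_i]$. So $\tilde u-u$ is even and has mean zero, and it is therefore orthogonal to linear functions. For a homogeneous cubic in $x-x_e$, the function $\tilde u-u$ is odd and hence orthogonal to constants.

On $\Omega_e$ the function $z$ differs from a linear function by $O(h|r_e|)$. Taylor expansion of $u$ at $x_e$ thus gives

$$\Big|\int_{\Omega_e}(\tilde u-u)z\Big|\lesssim h^4|u|_{2,\infty}h_e^{1/2}\|r_e\|_e+h^5|u|_{3,\infty}\|\nabla z\|_{\Omega_e}+h^5|u|_{4,\infty}\|z\|_{\Omega_e}.$$

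By (6.6), the sum over the parallelograms is $O(k^2h^4)C_u\|w_h\|_\Omega$. By (6.8), the integral over the remaining set is $O(h^{5/2})|u|_{2,\infty}\|z\|_\Omega=O(h^{5/2})C_u\|w_h\|_\Omega$. After multiplication by $k^2$ we again obtain the bound (6.9).

Hence $k\|w_h\|_\Omega\lesssim(k^5h^4+k^3h^{5/2})C_u$. Since $k^3h^{5/2}=(kh)^{1/2}(k^5h^4)^{1/2}\le kh+k^5h^4$, the theorem follows from (6.5). ∎

*Remark* 6.2. If $C_u\lesssim\|u\|_{1,k}$, the CIP-FEM reaches any fixed relative accuracy with $O(k^{5/2})$ unknowns. The corresponding number given by (6.4) for the linear FEM is $O(k^3)$.

## 7. An example on general meshes

The constants in Theorem 5.2 cannot be made to depend only on shape regularity and quasi-uniformity. The obstruction is the vanishing of the group velocity at a band edge of a periodic medium. See [5] for related concentration phenomena in continuous media.

**Proposition 7.1.** *Let $\Omega=(0,1)^2$, $p=1$ and $c_1>0$. There are $c_2>0$ and a sequence of wave numbers $k\to\infty$ with the following property. For each such $k$ there is a mesh with $kh\le c_1$, made of right triangles whose legs all agree in length up to a factor $2$, on which the FEM has a solution for $g=0$ and some $f$ with*

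$$u_h\ne0,\qquad\|u_h\|_{1,k}\ge c_2k\|f\|_\Omega .$$

*Proof.* Fix an integer $N\ge4$. Divide $\mathbb R^2$ by the lines $x_1\in\mathbb Z\cup N^{-1}(\mathbb Z+\frac12)$ and $x_2\in N^{-1}\mathbb Z$, and cut each rectangle along its rising diagonal. This mesh is periodic with respect to $\mathbb Z\times N^{-1}\mathbb Z$. Its periodic finite element functions are the $1$-periodic piecewise linear functions of $x_1$. Let $\mu$ be the smallest positive Galerkin eigenvalue of $-d^2/dx_1^2$ on this space.

We first show that $\mu$ is simple. Without the nodes $x_1\in\mathbb Z$ the mesh is uniform. Its smallest positive eigenvalue $\mu'$ is double and bounded independently of $N$, and the interpolant $w$ of $\cos2\pi x_1$ is an eigenfunction. For the hat function $\phi$ of the added node we have $\int w'\phi'=0$ but $\int w\phi\ne0$. So $w$ is not an eigenfunction in the larger space, and therefore $\mu<\mu'$. By interlacing, the next eigenvalue is at least $\mu'$.

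Let $x^i$ be the nodes of the plane mesh and $\phi_i$ their hat functions. Put $\mathsf B_{il}=\int(\nabla\phi_i\cdot\nabla\phi_l-\mu\phi_i\phi_l)$. On periodic vectors $\mathsf B$ is symmetric, and its kernel is spanned by a real vector $Y$. The periodic $\mathbb R^2$-valued vector

$$\mathbf b_i=\sum_l\mathsf B_{il}(x^l-x^i)Y_l$$

is orthogonal to $Y$, as one sees by exchanging $i$ and $l$. Hence $\mathsf B\mathbf Y'=-\mathbf b$ has a periodic solution $\mathbf Y'$.

Fix a nonzero $\theta_0\in C_c^\infty(\Omega)$ and put $\theta=\theta_0(\cdot/L)$ for a large integer $L$. Let $v$ be the finite element function with nodal values

$$v_i=\theta(x^i)Y_i+\nabla\theta(x^i)\cdot\mathbf Y_i' .$$

In the rest of the proof, constants may depend on $N$ and $\theta_0$. Taylor expansion of $\theta$ gives $(\mathsf Bv)_i=O(L^{-2})$. On the square $(0,L)^2$, the function $v$ vanishes near the boundary and $\|v\|_{L^2}\eqsim L$. The finite element function $F$ on this square with $\int F\phi_i=(\mathsf Bv)_i$ satisfies $\|F\|_{L^2}\lesssim L^{-1}$.

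Now put $u_h(x)=v(Lx)$, $f(x)=L^2F(Lx)$ and $k=L\sqrt\mu$. Then (2.1) holds with $J=0$ and $g=0$, and $k\|u_h\|_\Omega\gtrsim L\|f\|_\Omega$. Finally, $kh=\sqrt{2\mu}/N\le c_1$ if $N$ was chosen large enough. ∎

## 8. Concluding remarks

We have extended the stability theorem of Ihlenburg and Babuška to two and three dimensions. On the uniform refinements of any coarse mesh, a sufficiently large fixed number of elements per wavelength gives the bound (5.3) and the inf-sup estimate (5.4) for all $k\ge1$. For linear elements on convex polygons, this yields the estimates (6.3) and (6.4) without the mesh condition (1.2). It also shows that the penalty term (2.2) reduces the pollution error to $O(k^5h^4)$.

The constant $c_0$ depends on $\mathcal T_0$, and our proof gives no useful numerical value for it. In particular, we do not claim that it covers the values $kh=1$ and $kh=1/2$ used in the experiments of [9]. Proposition 7.1 shows that some restriction on the mesh is necessary. Smoothly graded meshes, sound-soft obstacles and variable coefficients are not treated here.
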